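\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Sd}{\mathbb S^{d-1}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}

\title[Maximal Christ--Journ\'e commutators with rough kernels]{Weak Endpoint Estimates for Maximal Christ--Journ\'e Commutators with Rough Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\ge2$, let $\Omega\in L\log L(\Sd)$ have mean zero, and write $m_{x,y}a$ for the average of $a$ over the segment joining $x$ and $y$. We show that
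\[
T^*f(x)=\sup_{0<\eps<\eps'}\Big|\int_{\eps<|x-y|\le\eps'}\frac{\Omega(x-y)}{|x-y|^d}F(m_{x,y}a)f(y)\,dy\Big|
\]
is of weak type $(1,1)$ and bounded on $L^2$ whenever $a\in\BMO(\Rd;\R^n)$ and $F\in C^2_b(\R^n)$. So is the $q$-variation of the truncations, for $q>2$. In particular, rough Christ--Journ\'e commutators of every order with bounded symbols are of weak type $(1,1)$, and their principal values exist almost everywhere on $L^1$. The proof stratifies dyadic cubes by the mass of the bad function and applies one microlocal estimate both to the symbol and to a dual function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the behaviour on $L^1$ of singular integrals whose kernels are irregular for two independent reasons. The angular part has no smoothness, and the kernel contains averages of a nonsmooth symbol over line segments. We first review what is known when only one of these features is present.

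\subsection{Background}
Let $d\ge2$, and let $\Omega\in L\log L(\Sd)$ have mean zero and be extended homogeneously of degree zero. Calder\'on and Zygmund \cite{CZ} proved that convolution with $\mathrm{p.v.}\,\Omega(z)|z|^{-d}$ is bounded on $L^p$ for $1<p<\infty$. After work of Christ and Rubio de Francia \cite{CR} and Hofmann \cite{Hof88}, Seeger \cite{See96} obtained the weak type $(1,1)$ in every dimension. Lai \cite{Lai25} treated the maximal truncations, and Bhojak and Shrivastava \cite{BS} their variation. Lai's method was extended by Lai and Xu \cite{LaiXu} to products of $\Omega(x-y)$ with standard kernels, and by Lin and Xue \cite{LX} to maximal commutators with a BMO function.

For a function $a$ on $\Rd$, put
\[
m_{x,y}a=\int_0^1a(tx+(1-t)y)\,dt .
\]
Given a convolution kernel $K$ and $a_1,\dots,a_n\in L^\infty$, the Christ--Journ\'e commutator of order $n$ is
\begin{equation}\label{eq:CJ}
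\mathcal C_K[a_1,\dots,a_n]f(x)=\mathrm{p.v.}\int K(x-y)\prod_{i=1}^n m_{x,y}a_i\ f(y)\,dy .
\end{equation}
When $d\ge2$, its kernel is not a standard kernel even if $K$ is smooth. For regular Calder\'on--Zygmund kernels $K$, the $L^p$ theory is due to Christ and Journ\'e \cite{CJ}, and was developed further by Seeger, Smart and Street \cite{SSS}. For such $K$ and $n=1$, the weak type $(1,1)$ was proved by Grafakos and Honz\'ik \cite{GH} in the plane and by Seeger \cite{See14} in general. Seeger asked about principal values, and about kernels $K(x-y)F(m_{x,y}a)$ with nonlinear $F$. Recently Bhojak, Kundu and Shrivastava \cite{BKS} proved the weak type $(1,1)$ of the maximal truncations for $n=1$, and Lai \cite{Lai26} proved that of \eqref{eq:CJ} for all $n$. These results too concern regular $K$.

Much less is known for $K(z)=\Omega(z)|z|^{-d}$. Hofmann \cite{Hof95} proved weighted $L^p$ bounds for bounded $\Omega$. At the endpoint, Ding and Lai \cite{DL} treated $n=1$ and $\Omega\in L\log L$ under the extra assumption $a,\widehat a\in L^1$. Liu, Liu and Shi \cite{LLS} extended that result under the same assumption on $a$. They record that the weak type $(1,1)$ for $a\in L^\infty$ is unknown, even for $n=1$ and bounded $\Omega$.

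\medskip
\noindent\textbf{Question.} Let $\Omega\in L\log L(\Sd)$ and $a_1,\dots,a_n\in L^\infty$. Is the rough commutator \eqref{eq:CJ} of weak type $(1,1)$? Is the same true of its maximal truncation?

\subsection{Main results}
The answer to both questions is yes. We work with the kernels of \cite{See96}. Thus $K$ is measurable and continuously differentiable along each ray, and for some $\omega\in L\log L(\Sd)$,
\begin{gather}
|K(r\theta)|+r|\partial_rK(r\theta)|\le\omega(\theta)r^{-d}\qquad(r>0,\ \theta\in\Sd),\label{eq:size}\\
\sup_{0<\eps<\eps'}\Big|\int_{\eps<|z|\le\eps'}K(z)\,dz\Big|<\infty.\label{eq:canc}
\end{gather}
This class contains $\Omega(z)|z|^{-d}$, as well as Calder\'on--Zygmund convolution kernels with the usual gradient bound. Let $C_b^2(\R^n)$ be the space of complex $C^2$ functions with $\|F\|_{C^2}=\sum_{|\alpha|\le2}\|\partial^\alpha F\|_\infty<\infty$. Define
\begin{gather*}
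T_{\eps,\eps'}f(x)=\int_{\eps<|x-y|\le\eps'}K(x-y)F(m_{x,y}a)f(y)\,dy,\qquad
T^*f=\sup_{0<\eps<\eps'}|T_{\eps,\eps'}f|,\\
V_qf=\sup_{N}\ \sup_{0<\eps_0<\dots<\eps_N}\Big(\sum_{i=1}^N|T_{\eps_{i-1},\eps_i}f|^q\Big)^{1/q}.
\end{gather*}

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $n\ge1$. Suppose that $K$ satisfies \eqref{eq:size} and \eqref{eq:canc} with $\omega\in L\log L(\Sd)$, that $a\in\BMO(\Rd;\R^n)$, and that $F\in C_b^2(\R^n)$. Put $\mathcal A=\|F\|_{C^2}(1+\|a\|_{\BMO})^2$.
\begin{enumerate}[(i)]
\item For every $\lambda>0$,
\[
|\{x\in\Rd:T^*f(x)>\lambda\}|\lesssim_{d,n,K}\frac{\mathcal A}{\lambda}\|f\|_1,
\qquad \|T^*f\|_2\lesssim_{d,n,K}\mathcal A\|f\|_2 .
\]
\item If in addition $\int_{\Sd}K(r\theta)\,d\sigma(\theta)=0$ for all $r>0$, then both estimates hold for $V_q$ for every $q>2$, with constants depending also on $q$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
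Let $K(z)=\Omega(z)|z|^{-d}$, where $\Omega\in L\log L(\Sd)$ has mean zero, and let $a_1,\dots,a_n\in L^\infty(\Rd)$. For $f\in L^p$, $1\le p\le2$, the principal value \eqref{eq:CJ} exists almost everywhere. The commutator, its maximal truncation and its $q$-variation, $q>2$, are of weak type $(1,1)$ and bounded on $L^p$ for $1<p\le2$, with norms at most $C_{d,n,p,q,\Omega}\prod_i\|a_i\|_\infty$.
\end{corollary}

The condition on $\Omega$ is the one required for convolution operators. Already for $F\equiv1$, the example of Weiss and Zygmund \cite{WZ} shows that it cannot be weakened to $L(\log L)^\alpha$ with $\alpha<1$. To our knowledge, Theorem \ref{thm:main} is new even for smooth $K$ in three respects: maximal truncations of order $n\ge2$, variational estimates, and unbounded symbols. In dimension one, nonlinear functions of BMO symbols were studied by Murai \cite{Mur}. Our proof does not use \cite{BKS} or \cite{Lai26}.

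\medskip
\noindent\textbf{Sketch and novelty of the proof.}
We follow the scheme of Lin and Xue \cite{LX}, which builds on \cite{Lai25}. Let the kernel live at a scale $2^s$ times that of the bad cubes. One splits the kernel at height $2^{\eta s}$, and sorts dyadic cubes into layers so that the supremum is replaced by sums with fixed coefficients. These sums are estimated by smoothing, Seeger's microlocal projections \cite{See96}, and interpolation between $L^1$ and $L^3$. A related treatment of maximal truncations appears in work of Krause and Lacey \cite{KL}.

In \cite{LX}, the symbol enters as $b(x)-b(y)$ and can be commuted with the projections. This is not possible for $F(m_{x,y}a)$, so we apply the projections to $a$ itself. Lemma \ref{lem:key} says that the high frequencies of a BMO function have small integrals along most rays issuing from the bad cubes. Applied to $a$, it makes the symbol smooth. Applied to a dual function, it disposes of the rough kernel.

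The gain in that lemma is relative to the volume of a cube, rather than to the mass of the bad function in it. We therefore define the layers by accumulated mass instead of by counting generations. The top layer is then small pointwise, and the other layers occupy a set of controlled measure. There are so few layers that the triangle inequality replaces the Rademacher--Menshov theorem, and the argument controls even $V_2$ of the bad part.

We know of no reference for the $L^2$ bounds in this generality, so we prove them. The use of Carleson measures for segment averages goes back to \cite{CJ}. The point here is to lose only one logarithm of the size of the kernel.

\medskip
Section \ref{sec:prelim} collects auxiliary facts. Section \ref{sec:red} reduces the endpoint bound to an $L^2$ theorem and an estimate for a linearized operator. The latter is proved in Section \ref{sec:lin}. Sections \ref{sec:L2} and \ref{sec:end} prove the $L^2$ theorem and finish the argument.

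\medskip
\noindent\textbf{Notation.}
We write $\langle f,g\rangle=\int fg$ and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. The uncentered Hardy--Littlewood maximal operator is $M$. A dyadic cube called $J$ always has side $\ell(J)=2^j$. We put $I_j=(2^{j-1},2^j]$, and $K_I=K\chi_{\{|z|\in I\}}$ for an interval $I$. Implicit constants may depend on $d,n,q$, on $\omega$, and on the supremum in \eqref{eq:canc}.

\section{Preliminaries}\label{sec:prelim}

Dividing $a$ by $1+\|a\|_{\BMO}$, and rescaling $F$ and its argument, we assume from now on that
\[
\|a\|_{\BMO}\le1,\qquad\|F\|_{C^2}\le1,\qquad\omega\ge1.
\]
Fix an even $\varpi\in C_c^\infty(\{|x|<1\})$ with $\varpi\ge0$ and $\int\varpi=1$. Let $P_t$ be convolution with $2^{-td}\varpi(2^{-t}\cdot)$. Fix also an even smooth $\varphi$ with $\chi_{\{|\xi|\le1\}}\le\varphi\le\chi_{\{|\xi|\le2\}}$. Let $S_j$ have multiplier $\varphi(2^j\xi)$, and put $\Delta_j=S_{j-1}-S_j$. The multiplier of $\Delta_j$ is supported in $2^{-j}\le|\xi|\le2^{2-j}$.

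\subsection{BMO and Carleson sequences}

\begin{lemma}\label{lem:bmo}
Let $\|u\|_{\BMO}\le1$.
\begin{enumerate}[(i)]
\item Let $y\in\Rd$, $t\le j$ and $1\le p<\infty$. If $v=u-P_tu$, or $v$ is $u$ minus the constant $P_ju(y)$, then
\[
\int_{\Sd}2^{-j}\int_0^{2^j}|v(y+r\theta)|^p\,dr\,d\sigma(\theta)\lesssim_p1 .
\]
\item If $\int H=0$ and $|H(x)|\le2^{-td}(1+2^{-t}|x|)^{-d-1}$, then $\|H*u\|_\infty\lesssim1$. In particular, $\|\nabla P_tu\|_\infty\lesssim2^{-t}$.
\item For every cube $R$ there is $v$ with $v=u-u_R$ on $9R$, $\|v\|_{\BMO}\lesssim1$ and $\|v\|_2^2\lesssim|R|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the John--Nirenberg inequality, the average of $|v|^{2dp}$ over $B(y,2^j)$ is $O_p(1)$. For $v=u-P_tu$, one first covers this ball by boundedly overlapping balls of radius $2^t$. The quantity in question equals $2^{-j}\int_{|w|<2^j}|v(y+w)|^p|w|^{1-d}dw$. H\"older's inequality applies because $|w|^{1-d}$ is locally in $L^{(2d)'}$.

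(ii) Subtract from $u$ its average on $B(x,2^t)$. The result has mean modulus $O(1+i)$ on $B(x,2^{t+i})$. Now sum over $i\ge0$.

(iii) Take $v=\zeta(u-u_R)$, where $\chi_{9R}\le\zeta\le\chi_{10R}$ and $|\nabla\zeta|\lesssim\ell(R)^{-1}$. On a cube $Q$ that meets $10R$ and has $\ell(Q)\le\ell(R)$, the mean oscillation of $v$ is $\lesssim1+|u_Q-u_R|\ell(Q)/\ell(R)\lesssim1$. On larger cubes the mean of $|v|$ is $O(1)$.
\end{proof}

By (i), $m_{x,y}a$ is defined for every $y$ and almost every $x$. For nonnegative functions $\beta_j$, put
\[
\|\beta\|_{\mathcal C}=\sup_{R\text{ dyadic}}\frac1{|R|}\sum_{2^j\le\ell(R)}\int_R\beta_j .
\]
Let $M_jG(x)=\inf_JMG$, where $J$ is the dyadic cube of side $2^j$ containing $x$. The Carleson embedding theorem and the $L^2$ bound for $M$ give
\begin{equation}\label{eq:embed}
\sum_j\int\beta_j(M_jG)^2\lesssim\|\beta\|_{\mathcal C}\|G\|_2^2 .
\end{equation}

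\begin{lemma}\label{lem:carl}
Let $\mu_{j,\iota}$ be finite complex measures with integral zero, supported in $\{|x|\le2^{j+1}\}$. Let $\pi_j$ be positive measures in the parameter $\iota$. If $\sum_j\int|\widehat{\mu_{j,\iota}}(\xi)|^2d\pi_j(\iota)\le C_1$ for all $\xi$, then $\beta_j=\int|\mu_{j,\iota}*a|^2d\pi_j(\iota)$ satisfies $\|\beta\|_{\mathcal C}\lesssim C_1$.
\end{lemma}

\begin{proof}
On $R$, and for $2^j\le\ell(R)$, we may replace $a$ by $(a-a_R)\chi_{5R}$. Apply Plancherel's theorem.
\end{proof}

\subsection{Variation norms}
Let $\gamma$ be a locally finite complex measure on $(0,\infty)$ without atoms. We write $\|\gamma\|_{V_q(I)}$ for the supremum of $(\sum_i|\gamma(I^i)|^q)^{1/q}$ over finite families of disjoint intervals $I^i\subset I$ that are relatively compact in $(0,\infty)$. We omit $I$ when $I=(0,\infty)$. For a sequence $(c_j)$, let $\|(c_j)\|_{v_q}$ be the supremum of $(\sum_i|\sum_{j\in I^i}c_j|^q)^{1/q}$ over finite families of disjoint finite intervals of integers. The next lemma is standard; see \cite{JSW} and, for (ii), \cite{LL}.

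\begin{lemma}\label{lem:var}
\begin{enumerate}[(i)]
\item Let $(Y_\iota)$ be a partition of $(0,\infty)$ into consecutive intervals with $|\gamma|(Y_\iota)<\infty$. For $q\ge2$,
\[
\|\gamma\|_{V_q}\le\|(\gamma(Y_\iota))\|_{v_q}+2\Big(\sum_\iota\|\gamma\|_{V_2(Y_\iota)}^2\Big)^{1/2}.
\]
\item If $I_{j,l,\nu}$, $1\le\nu\le2^l$, are the $2^l$ equal subintervals of $I_j$, then
\[
\|\gamma\|_{V_2(I_j)}\le\sqrt2\sum_{l\ge0}\Big(\sum_\nu|\gamma(I_{j,l,\nu})|^2\Big)^{1/2}.
\]
\item For $q>2$, $\big\|\,\|(\Delta_ju_j)\|_{v_q}\big\|_2\lesssim(\sum_j\|u_j\|_2^2)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), split each interval into a union of consecutive $Y_\iota$ and two end pieces. For (ii), split it into maximal intervals of the form $I_{j,l,\nu}$. There are at most two for each $l$.

For (iii) we use the following consequence of L\'epingle's inequality \cite[Theorem 1.1]{JSW}: for $q>2$, the $q$-variation of the sequence $(P_jH)_j$ has $L^2$ norm $\lesssim\|H\|_2$. The same holds for $(S_jH)_j$, since $\sum_j\|(S_j-P_j)H\|_2^2\lesssim\|H\|_2^2$. We may assume that $u_j=0$ outside one residue class modulo $3$. Put $H=\sum_j\Delta_ju_j$. Then $\|H\|_2^2\lesssim\sum_j\|u_j\|_2^2$, and $\sum_{j\ge i}\Delta_ju_j=S_{i-2}H$ for $i$ in that class.
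\end{proof}

\subsection{Integration along rays}
Put $m_zu(x)=m_{x,x-z}u$. For $k\in L^1$, define
\[
T[k]f(x)=\int k(z)F(m_za(x))f(x-z)\,dz .
\]
Then $|T[k]f|\le|k|*|f|$, and the transpose of $T[k]$ is $T[k(-\,\cdot)]$. We call $k$ a \emph{$(j,B)$-kernel} if it is supported in $\{2^{j-2}\le|z|\le2^j\}$ and, for every $\theta$, the function $r\mapsto k(r\theta)$ has total variation at most $B2^{-jd}$ on $(0,\infty)$. In particular, $|k|\le B2^{-jd}$. Set
\[
\cR_jv(x,\theta)=2^{-j}\sup_{0<r\le2^j}\Big|\int_0^rv(x+t\theta)\,dt\Big|,\qquad
\cR_jv(x)=\|\cR_jv(x,\cdot)\|_{L^2(\Sd)} .
\]

\begin{lemma}\label{lem:ray}
Let $v\in L^2_{\rm loc}$.
\begin{enumerate}[(i)]
\item If $k$ is a $(j,B)$-kernel and $Y\subset\Rd$ is convex, then $|T[k](\chi_Yv)|\lesssim B\,\cR_jv$ almost everywhere.
\item If $v\in L^2$, $l\ge0$ and $\widehat v$ is supported in $\{|\xi|\ge2^{l-j}\}$, then $\|\cR_jv\|_2\lesssim2^{-l/4}\|v\|_2$.
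\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, let $j=0$.

(i) We have $T[k](\chi_Yv)(x)=\int_{\Sd}\int\Phi_\theta(r)v(x+r\theta)\,dr\,d\sigma$, where
\[
\Phi_\theta(r)=r^{d-1}k(-r\theta)\chi_Y(x+r\theta)F(m_{x+r\theta,x}a).
\]
Since $\partial_r(m_{x+r\theta,x}a)=r^{-1}(a(x+r\theta)-m_{x+r\theta,x}a)$, the total variation of $\Phi_\theta$ is at most
\[
CB\Big(1+\int_0^1|a(x+r\theta)-P_0a(x)|\,dr\Big).
\]
By Lemma \ref{lem:bmo}(i), this has $L^2(\Sd)$ norm $O(B)$. Integrate by parts in $r$ and use the Cauchy--Schwarz inequality in $\theta$.

(ii) Put $U(x,\theta,r)=\int_0^rv(x+t\theta)\,dt$. For $r\le1$, Plancherel's theorem gives
\[
\iint|U|^2\,d\sigma\,dx\lesssim\int|\widehat v(\xi)|^2\int_{\Sd}\min(1,|\theta\cdot\xi|^{-2})\,d\sigma\,d\xi\lesssim2^{-l}\|v\|_2^2 .
\]
Now use $\sup_r|U|^2\le2\int_0^1|U||\partial_rU|\,dr$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Reduction of the main theorem and linearization}\label{sec:red}

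The good part of the Calder\'on--Zygmund decomposition will be handled by the following result, proved in Sections \ref{sec:L2} and \ref{sec:end}.

\begin{theorem}\label{thm:L2}
The operator $T^*$ is bounded on $L^2$. If the spherical means of $K$ vanish, then so is $V_q$ for $q>2$.
\end{theorem}

\noindent\textbf{Calder\'on--Zygmund decomposition.}
Decompose $f\in L^1$ at height $1$ as $f=g+h$. Here $\|g\|_2^2\lesssim\|f\|_1$ and $h=\sum_{Q\in\mathcal Q}h_Q$, where the cubes $Q$ are dyadic and disjoint, $h_Q$ is supported in $Q$, and
\begin{equation}\label{eq:CZ}
\int h_Q=0,\qquad\|h_Q\|_1\le2^{d+1}|Q|,\qquad\sum_Q|Q|\le\|f\|_1 .
\end{equation}
Put $h_j=\sum_{\ell(Q)=2^j}h_Q$ and $E^*=\bigcup_Q3Q$. Our aim is the following.

\begin{proposition}\label{prop:bad}
There is a constant $C_0$ such that $|\{x\notin E^*:V_2h(x)>C_0\}|\lesssim\|h\|_1$.
\end{proposition}

We shall deduce it from an estimate with no supremum, which is proved in Section \ref{sec:lin}.

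\begin{proposition}\label{prop:lin}
There is $\delta=\delta(d)\in(0,1/2)$ with the following property. Let $s\ge1$, let $R$ be a dyadic cube, and let $k_J$ be a $(j,B)$-kernel for each dyadic $J\subset R$. Then
\[
\Big\|\sum_{J\subset R}\chi_J\,T[k_J]h_{j-s}\Big\|_1\lesssim B2^{-\delta s}|R| .
\]
\end{proposition}

The rest of this section derives Proposition \ref{prop:bad} from Proposition \ref{prop:lin}.

\medskip
\noindent\textbf{Splitting the kernel by size.}
Let $\eta=\delta/32$ and $K^s(z)=K(z)\chi_{\{\omega(z/|z|)\le2^{\eta s}\}}$. Define measures on $(0,\infty)$ by
\[
\gamma_x^s(I)=\sum_jT[K^s_{I\cap I_j}]h_{j-s}(x).
\]
If $x\notin E^*$, $|z|\le2^j$ and $s\le0$, then $h_{j-s}(x-z)=0$. Hence, almost everywhere outside $E^*$,
\[
V_2h(x)\le\sum_{s\ge1}\|\gamma_x^s\|_{V_2}+Z(x),\qquad
Z=\sum_{s\ge1}\sum_j|K_{I_j}-K^s_{I_j}|*|h_{j-s}| .
\]
By \eqref{eq:size},
\[
\|Z\|_1\lesssim\|h\|_1\sum_{s\ge1}\int_{\{\omega>2^{\eta s}\}}\omega\,d\sigma\lesssim\|h\|_1\int\omega\log(e+\omega)\,d\sigma .
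\]
It therefore suffices to show that, for each $s\ge1$,
\begin{equation}\label{eq:goal}
|\{x:\|\gamma_x^s\|_{V_2}>C2^{-\eta s}\}|\lesssim2^{-\eta s}\|h\|_1 .
\end{equation}
Fix $s$, and put $B=2^{\eta s}$ and $\tau=2^{-\lceil8\eta s\rceil}$. Note that $\tau\ge2^{-s}$, and that $K^s_I$ is a $(j,CB)$-kernel for every interval $I\subset I_j$.

\medskip
\noindent\textbf{Stratification by mass.}
For dyadic $J$, let
\[
D_J=\frac1{|J|}\int_{3J}|h_{j-s}|,\qquad A_J=\sum_{J'\supsetneq J}D_{J'},\qquad A(x)=\sum_{J\ni x}D_J .
\]
Then $\|A\|_1=3^d\|h\|_1$. Since $D_J\le\|h\|_1/|J|$, the numbers $A_J$ are finite and tend to zero along every increasing chain of cubes. For $i\ge0$, divide the cubes with $i\tau\le A_J<(i+1)\tau$ into two classes:
\[
J\in\mathcal N_i\ \text{ if }A_J+D_J<(i+1)\tau,\qquad J\in\mathcal T_i\ \text{ otherwise}.
\]
Each child $J''$ of $J$ has $A_{J''}=A_J+D_J$. This has three consequences.
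\begin{enumerate}[(a)]
\item The cubes of $\mathcal N_i$ containing a given point have consecutive scales, and their $D_J$ add up to at most $\tau$.
\item The cubes of $\mathcal T_i$ are pairwise disjoint.
\item Every cube not in $\mathcal N_0$ is contained in a cube of $\mathcal T_0$.
\end{enumerate}
Moreover, $A\ge\tau$ on each cube of $\mathcal T_0$. Thus
\begin{equation}\label{eq:top}
\sum_{R\in\mathcal T_0}|R|\lesssim\tau^{-1}\|h\|_1 .
\end{equation}

\medskip
\noindent\textbf{Linearization.}
Cut $I_j$ into $\tau^{-1}$ equal intervals $I_{j,\nu}$. For $x\in J$,
\begin{equation}\label{eq:mass}
|\gamma_x^s|(I_j)\lesssim BD_J,\qquad|\gamma_x^s|(I_{j,\nu})\lesssim B\tau .
\end{equation}
The first bound follows from \eqref{eq:size}. For the second, the cubes of side $2^{j-s}\le\tau2^j$ that meet $\{y:|x-y|\in I_{j,\nu}\}$ have total measure $O(\tau2^{jd})$, and we apply \eqref{eq:CZ}. Define
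\[
U_i=\sum_{J\in\mathcal N_i}\chi_JT[K^s_{I_j}]h_{j-s},\qquad
U_{i,\nu}=\sum_{J\in\mathcal T_i}\chi_JT[K^s_{I_{j,\nu}}]h_{j-s}.
\]

Fix $x$ with $A(x)\le\tau^{-1/2}$. Cubes containing $x$ occur only in classes with $i\le\tau^{-3/2}$. We partition $(0,\infty)$ into finitely many intervals. For each $i$, take the union of the $I_j$ with $x\in J\in\mathcal N_i$, which is an interval by (a). If $x\in J\in\mathcal T_i$, take also each of the intervals $I_{j,\nu}$. The values of $\gamma_x^s$ on these intervals are $U_i(x)$ and $U_{i,\nu}(x)$.

By (a) and \eqref{eq:mass}, each interval has $|\gamma_x^s|$-measure $O(B\tau)$, and the total measure is $O(BA(x))$. In particular, $|U_0(x)|\lesssim B\tau$. Lemma \ref{lem:var}(i) yields
\[
\|\gamma_x^s\|_{V_2}\le U(x)+CB\tau+CB(\tau A(x))^{1/2}\le U(x)+C2^{-\eta s},
\]
where
\[
U=\sum_{1\le i\le\tau^{-3/2}}|U_i|+\sum_{0\le i\le\tau^{-3/2}}\sum_\nu|U_{i,\nu}| .
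\]
This sum has $O(\tau^{-5/2})$ terms. By (c), each term splits according to the cubes $R\in\mathcal T_0$. Apply Proposition \ref{prop:lin} in each $R$, with $k_J=0$ for the cubes that do not occur. Together with \eqref{eq:top}, this gives
\[
\|U\|_1\lesssim\tau^{-7/2}B2^{-\delta s}\|h\|_1\lesssim2^{-3\eta s}\|h\|_1 .
\]
Finally, $|\{A>\tau^{-1/2}\}|\lesssim\tau^{1/2}\|h\|_1$. Chebyshev's inequality now proves \eqref{eq:goal}, and hence Proposition \ref{prop:bad}.

\section{Estimate for the linearized operator}\label{sec:lin}

Fix $s\ge1$ and a dyadic cube $R$. In this section, $j$ ranges over the integers with $2^j\le\ell(R)$. Let $d\mu_j=|h_{j-s}|\chi_{3R}\,dx$. By \eqref{eq:CZ},
\begin{equation}\label{eq:mu}
\sum_j\mu_j(\Rd)\lesssim|R| .
\end{equation}

\begin{lemma}\label{lem:key}
Let $\delta=(256d(d+2))^{-1}$. If $\|u\|_{\BMO}\le1$, then
\[
\sum_j\int\cR_j(u-P_{j-s/2}u)\,d\mu_j\lesssim2^{-\delta s}|R| .
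\]
\end{lemma}

\subsection{Smoothing the symbol and the dual function}
\begin{proof}[Proof of Proposition \ref{prop:lin}, assuming Lemma \ref{lem:key}]
The series converges absolutely in $L^1$. Pair it with a function $u$ such that $|u|\le1$. The cube $J$ contributes $\int_{3J}h_{j-s}H_J$, where
\[
H_J(y)=\int k_J(z)F(m_{y+z,y}a)\,\chi_J(y+z)u(y+z)\,dz .
\]
Let $\widetilde H_J$ be the same integral with $a$ and $u$ replaced by $\widetilde a=P_{j-s/2}a$ and $\widetilde u=P_{j-s/2}u$.

We replace $u$ first, using Lemma \ref{lem:ray}(i) with $Y=J$. We then replace $a$, using $|\widetilde u|\le1$, the Lipschitz bound for $F$, and
\[
|m_{y+r\theta,y}v|\le4\cR_jv(y,\theta)\qquad(2^{j-2}\le r\le2^j).
\]
The result is
\begin{equation}\label{eq:replace}
|H_J-\widetilde H_J|\lesssim B\big(\cR_j(u-\widetilde u)+\cR_j(a-\widetilde a)\big).
\end{equation}

By Lemma \ref{lem:bmo}(ii), $|\nabla\widetilde a|+|\nabla\widetilde u|\lesssim2^{-j+s/2}$. If $y,y'$ lie in one cube of side $2^{j-s}$, then also
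\[
\int|k_J(z)||\chi_J(y+z)-\chi_J(y'+z)|\,dz\lesssim B2^{-s}.
\]
Hence $|\widetilde H_J(y)-\widetilde H_J(y')|\lesssim B2^{-s/2}$. The set $3J$ is a union of dyadic cubes of side $2^{j-s}$, and each $h_Q$ has mean zero. Therefore
\begin{equation}\label{eq:low}
\Big|\int_{3J}h_{j-s}\widetilde H_J\Big|\lesssim B2^{-s/2}\mu_j(3J).
\end{equation}
At a fixed scale, the cubes $3J$ have overlap $3^d$. Sum \eqref{eq:low} using \eqref{eq:mu}. Integrate \eqref{eq:replace} against $\mu_j$ over $3J$, and sum using Lemma \ref{lem:key} for $u$ and for the components of $a$. The total is $O(B2^{-\delta s}|R|)$.
\end{proof}

\subsection{Microlocal decomposition}
\begin{proof}[Proof of Lemma \ref{lem:key}]
The left side is unchanged if a constant is added to $u$, and it depends only on the values of $u$ in $9R$. By Lemma \ref{lem:bmo}(iii), we may assume that $\|u\|_{\BMO}\lesssim1$ and $\|u\|_2^2\lesssim|R|$. Put
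\[
u_j=u-P_{j-s/2}u,\qquad\Lambda=2^{s/(8d+16)},\qquad\kappa=\Lambda^{-1/(4d)} .
\]
We first prove that
\begin{equation}\label{eq:L1}
\sum_j\iint\cR_ju_j(y,\theta)\,d\sigma(\theta)\,d\mu_j(y)\lesssim\kappa^{1/2}|R| .
\end{equation}

\noindent\textbf{The ends of the segment.}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. For $0<r\le2^j$, put
\[
\psi_r(t)=\zeta\Big(\frac{t}{\kappa2^j}-1\Big)\zeta\Big(\frac{r-t}{\kappa2^j}\Big).
\]
This function is supported in $[\kappa2^j,r]$. It differs from $\chi_{[0,r]}$ only on a subset of $[0,r]$ of length at most $3\kappa2^j$. By the Cauchy--Schwarz inequality, Lemma \ref{lem:bmo}(i) and \eqref{eq:mu}, replacing $\chi_{[0,r]}$ by $\psi_r$ in the definition of $\cR_ju_j$ costs $O(\kappa^{1/2}|R|)$ in \eqref{eq:L1}. By continuity, we may take $r$ rational.

Choose a maximal $(2\Lambda)^{-1}$-separated set $\{e_\nu\}\subset\Sd$. Partition the sphere into measurable sets $E_\nu$ on which $|\theta-e_\nu|\le\Lambda^{-1}$. There are $O(\Lambda^{d-1})$ of them. Take a smooth $\Psi$ with $\chi_{[-2,2]}\le\Psi\le\chi_{[-4,4]}$, and let $G_\nu$ have multiplier $\Psi(\Lambda e_\nu\cdot\xi/|\xi|)$. For each $\xi\ne0$, only $O(\Lambda^{d-2})$ of these multipliers are nonzero. Thus
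\begin{equation}\label{eq:G}
\sum_\nu\|G_\nu u\|_2^2\lesssim\Lambda^{d-2}|R| .
\end{equation}
For $\theta\in E_\nu$, we write $u_j=(I-G_\nu)u_j+G_\nu u_j$.

\medskip
\noindent\textbf{The remainder.}
We claim that, for $\theta\in E_\nu$ and each $r$,
\begin{equation}\label{eq:rem}
\Big\|2^{-j}\int\psi_r(t)\,(I-G_\nu)u_j(\cdot+t\theta)\,dt\Big\|_\infty\lesssim2^{-s/4}.
\end{equation}
By scaling, take $j=0$. The function in \eqref{eq:rem} is obtained from $u$ by the multiplier
\[
\mathfrak m(\xi)=\widehat{\psi_r}(-\theta\cdot\xi)\,\big(1-\Psi(\Lambda e_\nu\cdot\xi/|\xi|)\big)\big(1-\widehat\varpi(2^{-s/2}\xi)\big).
\]
On its support, $|\theta\cdot\xi|\ge|\xi|/\Lambda$. Since $\kappa^{-1}\le\Lambda$, the derivatives of $\widehat{\psi_r}(t)$ of order at most $d+1$ are $O((1+|t|/\Lambda)^{-d-3})$. Let $|\xi|\approx2^l$ lie in the support of $\mathfrak m$, and let $|\alpha|\le d+1$. Applying $2^{l|\alpha|}\partial^\alpha$ to the three factors gives, respectively,
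\[
O\big(\Lambda^{2|\alpha|}(1+2^l\Lambda^{-2})^{-2}\big),\qquad O(\Lambda^{|\alpha|}),\qquad O(2^{l-s/2}).
\]
Hence the product of $\mathfrak m$ with the multiplier of $\Delta_{-l}$ has a kernel of mean zero that is bounded by
\[
Cc_l2^{ld}(1+2^l|x|)^{-d-1},\qquad c_l=\Lambda^{2d+2}2^{l-s/2}(1+2^l\Lambda^{-2})^{-2}.
\]
We have $\sum_{l\in\Z}c_l\lesssim\Lambda^{2d+4}2^{-s/2}=2^{-s/4}$, so Lemma \ref{lem:bmo}(ii) proves \eqref{eq:rem}. The measures $\mu_j$ are absolutely continuous. By Fubini's theorem, the remainder therefore contributes $O(2^{-s/4}|R|)$ to \eqref{eq:L1}.

\medskip
\noindent\textbf{The principal term.}
Let
\[
\Gamma_{j,\nu}=\{w:|w\cdot e_\nu|\le2^j,\ |w-(w\cdot e_\nu)e_\nu|\le2^j/\Lambda\},\qquad
W_\nu=\sum_j2^{-jd}\chi_{\Gamma_{j,\nu}}*\mu_j .
\]
Since $|G_\nu u_j|\lesssim M(G_\nu u)$, polar coordinates give
\[
\int_{E_\nu}2^{-j}\int_{\kappa2^j}^{2^j}|G_\nu u_j(y+t\theta)|\,dt\,d\sigma
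\lesssim\kappa^{1-d}2^{-jd}\int_{y+\Gamma_{j,\nu}}M(G_\nu u).
\]
Thus the principal term contributes at most $C\kappa^{1-d}\sum_\nu\int M(G_\nu u)W_\nu$.

We estimate $W_\nu$ as in \cite{See96}. For $i\le j$, the sets $y+\Gamma_{j,\nu}$ and $y'+\Gamma_{i,\nu}$ meet only if $y'\in y+2\Gamma_{j,\nu}$. Their intersection has measure $O(2^{id}\Lambda^{1-d})$. The bad cubes carrying the measures $\mu_i$, $i\le j$, are disjoint and have side at most $2^j/\Lambda$. Those meeting $y+2\Gamma_{j,\nu}$ therefore lie in $y+C\Gamma_{j,\nu}$. By \eqref{eq:CZ} and \eqref{eq:mu},
\[
\|W_\nu\|_2^2\lesssim\Lambda^{1-d}\sum_j2^{-jd}\int\sum_{i\le j}\mu_i(y+2\Gamma_{j,\nu})\,d\mu_j(y)\lesssim\Lambda^{2-2d}|R| .
\]
Combining this with \eqref{eq:G}, we bound the principal term by
\[
C\kappa^{1-d}(\Lambda^{d-2}|R|)^{1/2}(\Lambda^{d-1}\Lambda^{2-2d}|R|)^{1/2}=C\kappa^{1-d}\Lambda^{-1/2}|R|\lesssim\kappa|R| .
\]
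This proves \eqref{eq:L1}.

\medskip
\noindent\textbf{Interpolation.}
By Lemma \ref{lem:bmo}(i), $\|\cR_ju_j(y,\cdot)\|_{L^3(\Sd)}\lesssim1$. Hence
\[
\cR_ju_j(y)\lesssim\|\cR_ju_j(y,\cdot)\|_{L^1(\Sd)}^{1/4}.
\]
H\"older's inequality, \eqref{eq:mu} and \eqref{eq:L1} give $\sum_j\int\cR_ju_j\,d\mu_j\lesssim\kappa^{1/8}|R|=2^{-\delta s}|R|$.
\end{proof}

\section{$L^2$ estimates for bounded kernels}\label{sec:L2}

\begin{proposition}\label{prop:L2}
Let $B\ge2$ and $L=\log_2B$. Let $k_j$ be $(j,B)$-kernels with $\|k_j\|_1\le1$ and $\int k_j=0$, and put $T_j=T[k_j]$.
\begin{enumerate}[(i)]
\item We have $\sum_j\|T_jf\|_2^2\lesssim L\|f\|_2^2$.
\item If also $\int zk_j(z)\,dz=0$ for all $j$, then $\big\|\,\|(T_jf)\|_{v_q}\big\|_2\lesssim L\|f\|_2$ for $q>2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbf{Carleson estimates.}
Put $m_z'u(x)=2\int_0^1(1-t)u(x-tz)\,dt$ and, for $l\ge0$,
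\begin{align*}
\beta_j&=\int|k_j(z)|\big(|m_za-P_ja|^2+|m_z'a-P_ja|^2\big)\,dz+|2^j\nabla P_ja|^2,\\
\beta_{j,l}&=2^{-(j-l)d}\int_{|y|\le2^{j-l}}\int|k_j(z)||m_za(\cdot+y)-m_za|^2\,dz\,dy .
\end{align*}
The multipliers of $m_z$ and $m_z'$ are both $1+O(|z||\xi|)$ and $O(\min(1,|z\cdot\xi|^{-1}))$. Also,
\[
\int|k_j(z)|\min(1,|z\cdot\xi|^{-2})\,dz\lesssim\min(1,B|2^j\xi|^{-1}).
\]
Lemma \ref{lem:carl} therefore gives
\begin{equation}\label{eq:beta}
\begin{aligned}
\|(\beta_j)\|_{\mathcal C}&\lesssim\sup_\xi\sum_j\min(|2^j\xi|^2,1,B|2^j\xi|^{-1})\lesssim L,\\
\|(\beta_{j,l})_j\|_{\mathcal C}&\lesssim\sup_{\xi\ne0}\sum_j\min(1,|2^{j-l}\xi|^2)B|2^j\xi|^{-1}\lesssim B2^{-l}.
\end{aligned}
\end{equation}

\medskip
\noindent\textbf{Admissible sequences.}
Call a sequence $(f_j)$ \emph{admissible} if $|f_j|\le G$ for some $G$ with $\|G\|_2\le1$, and
\[
\sum_j\|\Delta_{j+m}f_j\|_2^2\le1\qquad\text{for every }m\in\Z .
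\]
The constant sequence $f/\|f\|_2$ is admissible. If $(f_j)$ is admissible, then so is a fixed multiple of $(f_j^0)$, where $f_j^0=S_jf_j$. Let $N=\lceil8L\rceil$. We have
\begin{equation}\label{eq:adm}
\sum_j\|2^j\nabla f_j^0\|_2^2\lesssim1,\qquad
\sum_j\|(S_{j-N}-S_j)f_j\|_2^2\lesssim L,\qquad
\sup_{|y|\le2^{j+1}}|f_j^0(\cdot+y)|\lesssim M_jG .
\end{equation}
The first bound follows from $S_j=\sum_{m\ge1}\Delta_{j+m}$ and Minkowski's inequality. The second follows from the bounded overlap of the Fourier supports. The third follows from the decay of the kernel of $S_j$. From \eqref{eq:embed}, \eqref{eq:beta} and \eqref{eq:adm},
\begin{equation}\label{eq:bf}
\sum_j\int\beta_j|f_j^0|^2\lesssim L .
\end{equation}
Below, $(f_j)$ and $(g_j)$ are admissible, and $g_j^0=S_jg_j$.

\medskip
\noindent\textbf{The square function.}
Let $\Pi_i$ be the Fourier projection onto $\{|\xi|\ge2^{-i}\}$. Lemma \ref{lem:ray}, applied to $T_j$ and to its transpose, shows that
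\begin{equation}\label{eq:smooth}
\|T_j\Pi_{j-l}\|_{2\to2}+\|\Pi_{j-l}T_j\|_{2\to2}\lesssim B2^{-l/4}\qquad(l\ge0).
\end{equation}
Write
\[
f_j=f_j^0+(S_{j-N}-S_j)f_j+\sum_{l\ge N}\Delta_{j-l}f_j .
\]
Since $\|T_j\|_{2\to2}\le1$, the images of the middle terms have $\ell^2(L^2)$ norm $O(L^{1/2})$. By \eqref{eq:smooth}, the last terms contribute at most $C\sum_{l\ge N}B2^{-l/4}\lesssim1$. For the first terms, $\int k_j=0$ gives
\[
T_jf_j^0=\int k_j(z)F(m_za)\big(f_j^0(\cdot-z)-f_j^0\big)dz+f_j^0\int k_j(z)\big(F(m_za)-F(P_ja)\big)dz .
\]
So $\|T_jf_j^0\|_2\lesssim\|2^j\nabla f_j^0\|_2+\|\beta_j^{1/2}f_j^0\|_2$. By \eqref{eq:adm} and \eqref{eq:bf},
\begin{equation}\label{eq:sq}
\sum_j\|T_jf_j\|_2^2\lesssim L .
\end{equation}
This proves (i).

\medskip
\noindent\textbf{High frequencies.}
We next show that
\begin{equation}\label{eq:tail}
\Big(\sum_j\|\Pi_{j-l}T_jf_j\|_2^2\Big)^{1/2}\lesssim B2^{-l/8}\qquad(l\ge0).
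\end{equation}
By \eqref{eq:smooth}, the part $f_j-f_j^0=\sum_{l'\ge0}\Delta_{j-l'}f_j$ contributes at most $CB\sum_{l'}2^{-\max(l,l')/4}\lesssim B2^{-l/8}$. For $f_j^0$, we use the following consequence of Plancherel's theorem:
\[
\|\Pi_iv\|_2^2\lesssim2^{-id}\int_{|y|\le2^i}\|v(\cdot+y)-v\|_2^2\,dy .
\]
The difference $T_jf_j^0(x+y)-T_jf_j^0(x)$ equals
\begin{multline*}
\int k_j(z)\big(F(m_za(x+y))-F(m_za(x))\big)f_j^0(x+y-z)\,dz\\
+\int k_j(z)F(m_za(x))\big(f_j^0(x+y-z)-f_j^0(x-z)\big)\,dz .
\end{multline*}
Consequently,
\[
\|\Pi_{j-l}T_jf_j^0\|_2^2\lesssim\int\beta_{j,l}(M_jG)^2+2^{-2l}\|2^j\nabla f_j^0\|_2^2 .
\]
The sum over $j$ is $O(B2^{-l})$, by \eqref{eq:embed}, \eqref{eq:beta} and \eqref{eq:adm}. This proves \eqref{eq:tail}.

Now write $g_j-g_j^0=(S_{j-N}-S_j)g_j+\sum_{l\ge N}\Pi_{j-l}\Delta_{j-l}g_j$. From \eqref{eq:adm}, \eqref{eq:sq} and \eqref{eq:tail},
\[
\sum_j|\langle T_jf_j,g_j-g_j^0\rangle|\lesssim L+\sum_{l\ge N}B2^{-l/8}\lesssim L .
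\]
Applying this to the transposed operators and to the pair $(g_j^0),(f_j)$, we also obtain
\[
\sum_j|\langle T_j(f_j-f_j^0),g_j^0\rangle|\lesssim L .
\]

\medskip
\noindent\textbf{Low frequencies.}
Assume now that the first moments vanish. It remains to treat $\langle T_jf_j^0,g_j^0\rangle$. For the moment write $f=f_j^0$, $g=g_j^0$ and $w=P_ja$. We have
\begin{align*}
F(m_za)f(\cdot-z)={}&F(w)f(\cdot-z)+\big(F(m_za)-F(w)\big)\big(f(\cdot-z)-f\big)\\
&+\big(F(m_za)-F(w)-\nabla F(w)\cdot(m_za-w)\big)f\\
&+\nabla F(w)\cdot(m_za-w)f .
\end{align*}
Integrate against $k_j(z)g(x)\,dz\,dx$, and call the four terms $X_1,\dots,X_4$. Put
\[
e_j=\|2^j\nabla f\|_2+\|2^j\nabla g\|_2+\|\beta_j^{1/2}f\|_2+\|\beta_j^{1/2}g\|_2 .
\]
By \eqref{eq:adm} and \eqref{eq:bf}, $\sum_je_j^2\lesssim L$. We check that $|X_i|\lesssim e_j^2$ for each $i$.

The moment conditions give $|\widehat{k_j}(\xi)|\lesssim|2^j\xi|^2$. Hence
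\[
|X_1|\lesssim\|2^j\nabla f\|_2\,\|2^j\nabla(F(w)g)\|_2\lesssim e_j^2 .
\]
The Cauchy--Schwarz inequality and Taylor's formula give
\[
|X_2|\lesssim\|\beta_j^{1/2}g\|_2\|2^j\nabla f\|_2,\qquad|X_3|\lesssim\int\beta_j|f||g| .
\]
For $X_4$, use the distributional identity $m_za-a=-\frac12z\cdot\nabla m_z'a$. Together with the moment conditions, it gives
\[
\int k_j(z)(m_za-w)\,dz=\sum_{i=1}^d\partial_iY_i,\qquad
Y_i=-\frac12\int z_ik_j(z)(m_z'a-w)\,dz .
\]
Here $|Y_i|\lesssim2^j\beta_j^{1/2}$. The functions $Y_i$ and $\sum_i\partial_iY_i$ are bounded, by Lemma \ref{lem:bmo}, and $\nabla F(w)fg\in W^{1,1}$. We may therefore integrate by parts:
\[
|X_4|\lesssim\int\beta_j^{1/2}\big(\beta_j^{1/2}|f||g|+|2^j\nabla f||g|+|f||2^j\nabla g|\big)\lesssim e_j^2 .
\]
Altogether, for any two admissible sequences,
\begin{equation}\label{eq:form}
\sum_j|\langle T_jf_j,g_j\rangle|\lesssim L .
\end{equation}

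\medskip
\noindent\textbf{Duality.}
To prove (ii), we may restrict $j$ to a finite interval. For each $x$, choose measurably disjoint intervals $I^i(x)$ that realize $\|(T_jf(x))\|_{v_q}$. By duality in $L^2(\ell^q)$, there are functions $g^i$ such that $G=(\sum_i|g^i|^{q'})^{1/q'}$ has $\|G\|_2\le1$ and
\[
\big\|\,\|(T_jf)\|_{v_q}\big\|_2=\sum_j\langle T_jf,g_j\rangle,\qquad g_j(x)=\sum_ig^i(x)\chi_{I^i(x)}(j).
\]
Clearly $|g_j|\le G$. For any functions $u_j$ and any $m$, Lemma \ref{lem:var}(iii) gives
\[
\Big|\sum_j\langle\Delta_{j+m}g_j,u_j\rangle\Big|\le\int G\,\|(\Delta_{j+m}u_j)\|_{v_q}\lesssim\Big(\sum_j\|u_j\|_2^2\Big)^{1/2}.
\]
Thus a fixed multiple of $(g_j)$ is admissible, and (ii) follows from \eqref{eq:form}.
\end{proof}

\section{Proofs of Theorems \ref{thm:L2} and \ref{thm:main}}\label{sec:end}

Put $p_0(z)=1$ and $p_i(z)=z_i$ for $1\le i\le d$. Choose $\phi^0,\dots,\phi^d\in C_c^\infty(\{\frac12<|z|<1\})$ with $\int\phi^ip_{i'}=\delta_{ii'}$, and let $\phi_j^i=2^{-jd}\phi^i(2^{-j}\cdot)$.

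\begin{lemma}\label{lem:LlogL}
Let $0<t\le1$. Suppose that $k_j$ is supported in $\{2^{j-2}\le|z|\le2^j\}$ and that $\int k_j=0$. Suppose also that, for every $\theta$, the function $r\mapsto k_j(r\theta)$ has total variation $\lesssim2^{-jd}\omega(\theta)$, and $\int_0^\infty|k_j(r\theta)|r^{d-1}dr\lesssim t\,\omega(\theta)$. Then
\[
\Big(\sum_j\|T[k_j]f\|_2^2\Big)^{1/2}\lesssim t\log(2/t)\|f\|_2 .
\]
If the first moments of the $k_j$ vanish as well, then the same bound holds for $\big\|\,\|(T[k_j]f)\|_{v_q}\big\|_2$ when $q>2$.
\end{lemma}

\begin{proof}
For $m\ge0$, let $\Sigma_m=\{2^m\le\omega<2^{m+1}\}$ and $w_m=2^{-m}+\int_{\Sigma_m}\omega\,d\sigma$. Then $\sum_m(m+1)w_m<\infty$. Let $\widetilde k_j^m(z)=k_j(z)\chi_{\Sigma_m}(z/|z|)$, and put
\[
k_j^m=\widetilde k_j^m-\sum_i\phi_j^i\int\widetilde k_j^m(z)p_i(2^{-j}z)\,dz .
\]
Here $i=0$ for the first assertion, and $0\le i\le d$ for the second. The corresponding moments of $k_j^m$ vanish. The corrections add up to zero, so $\sum_mk_j^m=k_j$ in $L^1$. Moreover, $\|k_j^m\|_1\lesssim tw_m$, and $k_j^m$ is a $(j,C2^m)$-kernel. Proposition \ref{prop:L2} thus applies to $k_j^m/(Ctw_m)$ with $B=C4^m/t$. Summing over $m$ gives the bound
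\[
C\sum_mtw_m\big(m+\log(2/t)\big)\|f\|_2\lesssim t\log(2/t)\|f\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Choose numbers $c_j^0$ with $c_0^0=0$ and $c_j^0-c_{j-1}^0=\int K_{I_j}$. For $1\le i\le d$, let $c_j^i=2^{-j}\int_{|z|\le2^j}z_iK(z)\,dz$. All these numbers are bounded, by \eqref{eq:canc} and \eqref{eq:size}. Set
\[
\rho_j=\sum_{i=0}^dc_j^i\phi_j^i,\qquad k_j=K_{I_j}-\rho_j+\rho_{j-1}.
\]
The moments of $k_j$ of orders zero and one vanish, and
\begin{equation}\label{eq:tele}
\sum_{j=l}^{l'}K_{I_j}=\sum_{j=l}^{l'}k_j+\rho_{l'}-\rho_{l-1}.
\end{equation}
By Lemma \ref{lem:LlogL} with $t=1$, the function $\|(T[k_j]f)\|_{v_q}$ has $L^2$ norm $\lesssim\|f\|_2$.

Let $M_\omega f(x)=\sup_{r>0}r^{-d}\int_{|z|<r}\omega(z/|z|)|f(x-z)|\,dz$. This operator is bounded on $L^2$ by the method of rotations. It dominates a constant multiple of $|T[\rho_j]f|$, and of $|T[K_I]f|$ for $I\subset I_j$. Hence \eqref{eq:tele} gives
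\[
T^*f\lesssim\|(T[k_j]f)\|_{v_3}+M_\omega f,
\]
which proves the first assertion.

Suppose now that the spherical means of $K$ vanish. Then $\int\rho_j=c_j^0=0$. Let $\gamma_x(I)=T[K_I]f(x)$. By Lemma \ref{lem:var}(i) and \eqref{eq:tele},
\[
V_qf(x)\le\|(T[k_j]f(x))\|_{v_q}+2\Big(\sum_j|T[\rho_j]f(x)|^2\Big)^{1/2}+2\Big(\sum_j\|\gamma_x\|_{V_2(I_j)}^2\Big)^{1/2}.
\]
Lemma \ref{lem:LlogL} bounds the first two terms in $L^2$. For fixed $l$ and $\nu$, it also applies to the kernels $K_{I_{j,l,\nu}}$, $j\in\Z$, with $t=2^{-l}$. By Lemma \ref{lem:var}(ii) and Minkowski's inequality, the $L^2$ norm of the last term is at most
\[
C\sum_{l\ge0}\Big(\sum_{\nu=1}^{2^l}\sum_j\|T[K_{I_{j,l,\nu}}]f\|_2^2\Big)^{1/2}\lesssim\sum_{l\ge0}2^{-l/2}(l+1)\|f\|_2\lesssim\|f\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The $L^2$ bounds are Theorem \ref{thm:L2}. Let $S$ be $T^*$ in case (i), and $V_q$ in case (ii). In the notation of Section \ref{sec:red}, $Sf\le Sg+V_2h$. Theorem \ref{thm:L2} and Proposition \ref{prop:bad} give
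\[
|\{Sf>C_0+1\}|\le\|Sg\|_2^2+|E^*|+|\{x\notin E^*:V_2h(x)>C_0\}|\lesssim\|f\|_1 .
\]
Replacing $f$ by a multiple of itself yields every level $\lambda>0$. Undoing the normalization of Section \ref{sec:prelim} produces the factor $\mathcal A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Normalize so that $\|a_i\|_\infty\le1$, and regard $a=(a_1,\dots,a_n)$ as taking values in $\mathbb C^n=\R^{2n}$. Choose $F\in C_c^\infty(\mathbb C^n)$ equal to the product of the coordinates on the closed unit polydisc. Theorem \ref{thm:main} applies with $\omega=(d+1)|\Omega|$, and Marcinkiewicz interpolation gives the $L^p$ bounds. In particular, $V_3f$ is finite almost everywhere. At each point where it is finite, $T_{\eps,\eps'}f$ converges as $\eps\to0$ and $\eps'\to\infty$, and the limit is dominated by $T^*f$.
\end{proof}

\end{document}
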